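\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Sp}{\mathbb S}
\newcommand{\Lk}{\mathfrak L}
\newcommand{\Om}{\Omega}
\newcommand{\la}{\lambda}
\newcommand{\om}{\omega}

\title{On spectral partitions and the Payne--P\'olya--Weinberger
conjecture: the case of the first seven ratios}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Payne, P\'olya and Weinberger conjectured in 1956 that the ratio
$\la_{m+1}/\la_m$ of consecutive Dirichlet eigenvalues never exceeds the
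value of $\la_2/\la_1$ for the ball. Ashbaugh and Benguria proved this
for $m\le 3$. We prove it for $m=4$ in every dimension, and for all
$m\le 7$ in the plane. The proofs combine spectral partitions with the
Lyusternik--Shnirelman theorem and a double covering argument. They also
show that, in genus zero, the minimal energies of $3$- and $4$-partitions
are at most the fifth and the sixth eigenvalue. The conjecture remains
open for larger $m$.
\end{abstract}

\section{Introduction}

Let $\Om\subset\R^n$, $n\ge2$, be a nonempty bounded open set, and let
$\la_1(\Om)\le\la_2(\Om)\le\dots$ be the eigenvalues of its Dirichlet
Laplacian, repeated according to multiplicity. For a ball $B$ we put
\[
\kappa_n=\frac{\la_2(B)}{\la_1(B)}=\frac{j_{n/2,1}^2}{j_{n/2-1,1}^2},
\]
so that $\kappa_2\approx2.5387$. The inequality
$\la_{m+1}\le(1+4/n)\la_m$ holds for every $m$. It was proved in
\cite{PPW} for $n=2$ and in \cite{Th} in general. The following
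improvement was proposed in \cite{PPW} for the plane; see \cite{As,He} for
its history and its $n$-dimensional form.

\begin{conjecture}[Payne--P\'olya--Weinberger 1956]\label{conj}
For every $\Om$ and every $m\ge1$,
\[
\la_{m+1}(\Om)\le\kappa_n\,\la_m(\Om).
\]
\end{conjecture}

The constant cannot be lowered, since $m$ disjoint equal balls give
equality. Ashbaugh and Benguria settled the case $m=1$ in \cite{AB1}. In
\cite{AB2} they applied that result to the nodal domains of a second
eigenfunction and obtained $\la_4\le\kappa_n\la_2$, which covers $m=2$ and
$m=3$. To our knowledge no case $m\ge4$ has been settled since, in any
dimension $n\ge2$. Our aim is to prove the following theorem.

\begin{theorem}\label{main}
Let $\Om\subset\R^n$ be a nonempty bounded open set.
\begin{enumerate}
\item[(i)] In every dimension, $\la_5(\Om)\le\kappa_n\la_4(\Om)$.
\item[(ii)] If $n=2$, then $\la_6(\Om)\le\kappa_2\la_5(\Om)$ and
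$\la_8(\Om)\le\kappa_2\la_6(\Om)$.
\end{enumerate}
Hence Conjecture \ref{conj} holds for $m\le4$ in all dimensions and for
$m\le7$ in the plane, and in each of these cases the maximum of
$\la_{m+1}/\la_m$ is $\kappa_n$.
\end{theorem}

We do not prove the conjecture for $m\ge8$ in the plane, nor for $m\ge5$
when $n\ge3$, and we do not classify the cases of equality.

The argument of \cite{AB2} stops at $m=3$ because a higher eigenfunction
may still have only two nodal domains. We replace nodal partitions of
eigenfunctions by partitions selected by a topological argument. Following
\cite{HHOT1}, we call $k$-\textbf{partition} of $\Om$ a family of $k$
pairwise disjoint nonempty open subsets $D_1,\dots,D_k$, and we set
\[
\Lk_k(\Om)=\inf\ \max_{1\le i\le k}\la_1(D_i),
\]
the infimum being taken over all $k$-partitions. Theorem \ref{main} rests
on two statements.

\begin{proposition}\label{four}
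Let $\Om\subset\R^n$ be bounded, open and connected, and let
$\Lambda>\la_4(\Om)$. Then
\[
\la_5(\Om)\le\sup\{\la_2(D): D\subset\Om\text{ open},\
\la_1(D)<\Lambda\}.
\]
\end{proposition}

\begin{proposition}\label{planar}
Let $\Om$ be a nonempty bounded open subset of $\R^2$, or a nonempty open
subset of the two-dimensional sphere endowed with any smooth metric. Then
\[
\Lk_3(\Om)\le\la_5(\Om)\qquad\text{and}\qquad\Lk_4(\Om)\le\la_6(\Om).
\]
\end{proposition}

We borrow the pairing of spectral partitions with an antipodal argument
from the work in which Helffer, Hoffmann-Ostenhof and
Terracini \cite{HHOT2} found the minimal $3$-partition of $\Sp^2$. They
compare a partition with its antipodal image, use the
Lyusternik--Shnirelman theorem to put it in a special position, and lift
it to a double covering where the min-max principle applies. Here the
antipodal map acts on a sphere of linear combinations of eigenfunctions,
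and it exchanges the two cells $\{f>0\}$ and $\{f<0\}$. The steps are as
follows.
\begin{enumerate}
\item The first four eigenfunctions produce a family of $2$-partitions
indexed by $\Sp^2$, all of energy less than $\Lambda$
(Section \ref{sfamily}).
\item Each cell carries two test functions. A lift to the double covering
of $SO(3)$ shows that, for some member of the family, a combination of
them is orthogonal to the first four eigenfunctions. This gives
Proposition \ref{four} (Section \ref{scover}).
\item In genus zero, two disjoint connected cells can be replaced, in a
continuous way, by two distinct points of $\Sp^2$ (Section \ref{stop}).
\item The Lyusternik--Shnirelman theorem then forces a third cell to
appear among the combinations of five eigenfunctions, and a fourth among
the combinations of six. This gives Proposition \ref{planar}
(Section \ref{sLS}).
\end{enumerate}
The last section concludes the proof of Theorem \ref{main}, extends it to
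curved spaces and discusses the remaining cases.

\begin{remark}
The idea of applying the Borsuk--Ulam theorem to a space of
eigenfunctions, sorted by the topology of their nodal sets, is due to
S\'evennec \cite{Se}. Otal and Rosas \cite{OR} extended it to combinations
of eigenfunctions with different eigenvalues. Step 4 is in their spirit.
The inequality $\Lk_3\le\la_5$ can be seen as a stable form of Cheng's
theorem \cite{Ch} that the second eigenvalue of a sphere has multiplicity
at most three. Higher-order Cheeger inequalities \cite{LGT,Li} also produce
$k$ disjoint sets from $k$ eigenfunctions, but they lose a factor depending
on $k$. Conjecture \ref{conj} allows no such loss, and in Proposition
\ref{planar} we shift the index instead.
\end{remark}

\section{Definitions, notation and previous results}

Eigenvalues of an open set $D$ are defined by the min-max principle for
$Q(v)=\int|\nabla v|^2$ on $H^1_0(D)$. They decrease when $D$ increases,
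and $\la_1(\emptyset)=+\infty$. We write $\|\cdot\|$ for the $L^2$ norm and
$f^\pm=\max(\pm f,0)$. Since a function of $C_c^\infty(D)$ meets finitely
many components of $D$, the number $\la_1(D)$ is the infimum of $\la_1$
over these components.

\begin{theorem}[Ashbaugh--Benguria \cite{AB1}]\label{AB}
Every nonempty bounded open set $D\subset\R^n$ satisfies
$\la_2(D)\le\kappa_n\la_1(D)$.
\end{theorem}

No regularity or connectedness is needed here. Indeed, one can apply the
inequality to smooth connected sets $D'\Subset D$ with $\la_1(D')$
arbitrarily close to $\la_1(D)$, and use $\la_2(D)\le\la_2(D')$.

Taking two eigenfunctions in each cell of a $k$-partition, as is done for
nodal partitions in \cite{AB2}, we obtain from the min-max principle
\begin{equation}\label{double}
\la_{2k}(\Om)\le\kappa_n\,\Lk_k(\Om).
\end{equation}

In Sections \ref{sfamily}--\ref{sLS} an integer $m$ and a number
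$\Lambda>\la_m(\Om)$ are fixed. We denote by $u_1,\dots,u_m$ orthonormal
eigenfunctions for $\la_1(\Om),\dots,\la_m(\Om)$, and by $E$ their real
span. The $u_j$ are bounded and smooth in $\Om$, so convergence in $E$ is
uniform convergence. For $f\in E$ we put
\[
D(f)=\{x\in\Om: f(x)>0\}.
\]

\begin{definition}
An open set $D\subset\Om$ is \textbf{low} if $\la_1(D)<\Lambda$. We denote
by $A_j$ the set of all $f\in E$ such that $D(f)$ contains $j$ pairwise
disjoint low sets.
\end{definition}

In particular, $f\in A_1$ if and only if $D(f)$ is low.

\begin{lemma}\label{low}
\begin{enumerate}
\item[(i)] A low set has a low component, and it contains a compact set
whose interior is low.
\item[(ii)] Each $A_j$ is open in $E$.
\item[(iii)] If $f\in E\setminus\{0\}$, then $f\in A_1$ or $-f\in A_1$.
\end{enumerate}
\end{lemma}

\begin{proof}
The first part of (i) was noted above. For the second, take the support of
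a function $\varphi\in C_c^\infty(D)$ with $Q(\varphi)<\Lambda\|\varphi\|^2$.
Statement (ii) follows, because positivity on a compact set is an open
condition in $E$.

For (iii), we first recall why $f^+\in H^1_0(D(f))$. Let
$\varphi_j\in C_c^\infty(\Om)$ tend to $f$ in $H^1$, and let
$\varepsilon>0$. The functions $\min(\varphi_j^+,(f-\varepsilon)^+)$ have
compact support in $D(f)$ and tend to $(f-\varepsilon)^+$ in $H^1$. The
latter tends to $f^+$ as $\varepsilon\to0$. Likewise
$f^-\in H^1_0(D(-f))$. Now
\[
Q(f^+)+Q(f^-)=Q(f)\le\la_m(\Om)\big(\|f^+\|^2+\|f^-\|^2\big).
\]
So one of $f^\pm$ is nonzero and has Rayleigh quotient at most
$\la_m(\Om)<\Lambda$.
\end{proof}

\section{A symmetric family of $2$-partitions}\label{sfamily}

In this section and the next one, $\Om\subset\R^n$ is connected and $m=4$.
We choose $u_1>0$.

\begin{lemma}\label{family}
There is a continuous map $\Sp^2\ni\om\mapsto f_\om\in E\setminus\{0\}$
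such that, for every $\om$, we have $f_{-\om}=-f_\om$ and the set
$D(f_\om)$ is low.
\end{lemma}

\begin{proof}
Put $g_\om=\om_1u_2+\om_2u_3+\om_3u_4$ and
\[
I(\om)=\{t\in\R: g_\om+tu_1\in A_1\}.
\]
The sets $D(g_\om+tu_1)$ increase with $t$ and exhaust $\Om$, which is low.
By Lemma \ref{low}, $I(\om)$ is therefore a nonempty open interval,
unbounded above. For the same reason,
\[
-I(-\om)=\{t\in\R:-(g_\om+tu_1)\in A_1\}
\]
is a nonempty open interval, unbounded below. These two intervals cover
$\R$ by Lemma \ref{low}(iii). Hence their intersection $J(\om)$ is a
nonempty interval, and $J(-\om)=-J(\om)$.

Since $A_1$ is open, a number $t\in J(\om)$ also belongs to $J(\om')$ for
all $\om'$ close to $\om$. A partition of unity on $\Sp^2$ then gives a
continuous function $\tau_0$ with $\tau_0(\om)\in J(\om)$. Its odd part
\[
\tau(\om)=\tfrac12\big(\tau_0(\om)-\tau_0(-\om)\big)
\]
is the midpoint of two elements of $J(\om)$, so it lies in $J(\om)$. We
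take $f_\om=g_\om+\tau(\om)u_1$.
\end{proof}

\section{Covering argument and proof of Proposition \ref{four}}
\label{scover}

\subsection{Frames and the antipodal map}

\begin{lemma}\label{frames}
Let $p,q:\Sp^2\to\R^4$ be continuous. Then, for some $\om\in\Sp^2$, the
vectors $p(\om)$, $q(\om)$, $p(-\om)$, $q(-\om)$ are linearly dependent.
\end{lemma}

\begin{proof}
Suppose that they are independent for every $\om$. Then so are
\[
p(\om)+p(-\om),\qquad q(\om)+q(-\om),\qquad p(\om)-p(-\om).
\]
The Gram--Schmidt process turns these into continuous orthonormal fields
$e_1,e_2,e_3$, with $e_1,e_2$ even and $e_3$ odd.

Identify $\R^4$ with the quaternions. Then $v=\bar e_1e_2$ and
$w=\bar e_1e_3$ are orthonormal and purely imaginary, $v$ is even and $w$
is odd. The matrix $R(\om)\in SO(3)$ with columns $v,w,v\times w$ thus
satisfies
\[
R(-\om)=R(\om)\,\mathrm{diag}(1,-1,-1).
\]

Consider the double covering $\pi:\Sp^3\to SO(3)$ given by
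$\pi(h)x=hx\bar h$. It is a group homomorphism, and the two preimages of
$\mathrm{diag}(1,-1,-1)$ are $\pm i$. As $\Sp^2$ is simply connected, $R$
has a continuous lift $h:\Sp^2\to\Sp^3$. The continuous function
$h(\om)^{-1}h(-\om)$ takes its values in $\{i,-i\}$, so it is a constant
$c$. Replacing $\om$ by $-\om$ gives $c^{-1}=c$. This contradicts
$c^2=-1$.
\end{proof}

\subsection{A family of Schr\"odinger operators}

Let $M$ be the supremum in Proposition \ref{four}. We may assume that it is
finite. The eigenfunctions of $D(f_\om)$ need not depend continuously on
$\om$, so we replace the Dirichlet condition on the interface by a large
potential.

For $\sigma>0$, let $H_\om$ be the Dirichlet realization of
$-\Delta+\sigma f_\om^-$ in $\Om$, and let
$\mu_1(\om),\mu_2(\om),\dots$ be its eigenvalues. Since $\Om$ is connected,
$\mu_1(\om)$ is simple. The potential vanishes on the low set $D(f_\om)$,
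hence
\begin{equation}\label{mu2}
\mu_2(\om)\le\la_2(D(f_\om))\le M.
\end{equation}
Let $W_\om$ be the sum of the eigenspaces of $H_\om$ for $\mu_1(\om)$ and
$\mu_2(\om)$, and let $\Pi$ be the orthogonal projection of $L^2(\Om)$ onto
$E$.

\begin{lemma}\label{pair}
For every $\sigma>0$ there exist $\om\in\Sp^2$, $a\in W_\om$ and
$b\in W_{-\om}$ such that
\[
\|a\|^2+\|b\|^2=1\qquad\text{and}\qquad\Pi(a+b)=0.
\]
\end{lemma}

\begin{proof}
Suppose first that $\dim W_\om\ge3$ for some $\om$. Then
$W_\om\times W_{-\om}$ has dimension at least $5$, while $\dim E=4$. So the
linear map $(a,b)\mapsto\Pi(a+b)$ has a nontrivial kernel.

Otherwise $\mu_1(\om)$ and $\mu_2(\om)$ are simple for every $\om$. The
potential depends continuously on $\om$ in $L^\infty(\Om)$, so the two
eigenprojections are continuous in $\om$. For each of the two eigenvalues,
the real normalized eigenfunctions form a double covering of $\Sp^2$, which
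must be trivial. We can therefore choose an orthonormal basis
$\phi_\om,\psi_\om$ of $W_\om$ which depends continuously on $\om$.

Apply Lemma \ref{frames} to $p(\om)=\Pi\phi_\om$ and $q(\om)=\Pi\psi_\om$.
The resulting linear relation gives $a\in W_\om$ and $b\in W_{-\om}$, not
both zero, with $\Pi(a+b)=0$. In both cases it remains only to normalize.
\end{proof}

\subsection{End of the proof}

Let $\om_\sigma,a_\sigma,b_\sigma$ be given by Lemma \ref{pair}. Since
$f_{-\om}^-=f_\om^+$, inequality \eqref{mu2} yields
\begin{equation}\label{bound}
Q(a_\sigma)+Q(b_\sigma)+\sigma\int_\Om
\big(f_{\om_\sigma}^-a_\sigma^2+f_{\om_\sigma}^+b_\sigma^2\big)\le M.
\end{equation}
Along a sequence $\sigma\to\infty$ we have $\om_\sigma\to\om$,
$a_\sigma\to a$ and $b_\sigma\to b$, the last two limits being weak in
$H^1_0(\Om)$ and strong in $L^2(\Om)$. Thus
\[
\|a\|^2+\|b\|^2=1,\qquad\Pi(a+b)=0,\qquad Q(a)+Q(b)\le M.
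\]
Dividing \eqref{bound} by $\sigma$, we see that $a=0$ almost everywhere on
$\{f_\om<0\}$ and $b=0$ almost everywhere on $\{f_\om>0\}$.

The function $f_\om$ is real analytic and not identically zero in the
connected set $\Om$, so its zero set has measure zero. Hence $ab=0$ almost
everywhere. The gradient of an $H^1$ function vanishes almost everywhere on
its zero set, so also $\nabla a\cdot\nabla b=0$ almost everywhere.

Consequently $a+b\in H^1_0(\Om)$ has norm one, is orthogonal to
$u_1,\dots,u_4$, and satisfies $Q(a+b)\le M$. This gives
$\la_5(\Om)\le M$ and proves Proposition \ref{four}. \qed

\section{Topological properties of $2$-partitions in genus zero}
\label{stop}

In this section and the next one, $\Om$ is as in Proposition \ref{planar}.
A plane set is identified with its stereographic image, so that
$\Om\subset\Sp^2\subset\R^3$ in all cases. This identification is used only
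for topological purposes and does not change the operator.

\subsection{Filling the holes of a cell}

\begin{definition}
A function $f\in E$ is \textbf{simple} if both $f$ and $-f$ belong to
$A_1\setminus A_2$.
\end{definition}

If $f$ is simple, then $D(f)$ has exactly one low component, which we call
$D_0(f)$. The connected sets $D_0(f)$ and $D_0(-f)$ are disjoint.

A \textbf{core} of $f$ is a compact connected surface with smooth boundary
$C\subset D_0(f)$ whose interior is low. Every compact subset of $D_0(f)$
lies in the interior of a core. For a core $C$, let $U_C$ be the component
of $\Sp^2\setminus C$ which contains $D_0(-f)$, and put
\[
\widehat C=\Sp^2\setminus U_C .
\]
By the Jordan--Schoenflies theorem, each component of $\Sp^2\setminus C$ is
an open disc bounded by one boundary curve of $C$. Hence $\widehat C$ is a
closed topological disc containing $C$. We define $G(f)$ as the union of
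the discs $\widehat C$ over all cores $C$ of $f$.

\begin{lemma}\label{fill}
Let $f$ be simple, and let $X$ be a compact subset of $G(f)$.
\begin{enumerate}
\item[(i)] There is a core $C$ of $f$ with $X\subset\widehat C$.
\item[(ii)] We have $X\subset G(g)$ for every simple $g$ close enough to
$f$.
\item[(iii)] The sets $G(f)$ and $G(-f)$ are disjoint.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Let $C$ and $C_1$ be cores with $C$ in the interior of $C_1$. The
closure of $U_{C_1}$ is connected, does not meet $C$, and contains
$D_0(-f)$. It is therefore contained in $U_C$, which means that
$\widehat C$ lies in the interior of $\widehat C_1$. Any finitely many
cores lie in the interior of a single core. So the interiors of the discs
$\widehat C$ form a directed open cover of $G(f)$, and (i) follows by
compactness.

(ii) Take $C$ as in (i), and let $C'$ be a core of $-f$. If $g$ is close to
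$f$, then $g>0$ on $C$ and $g<0$ on $C'$. The component of $D(g)$
containing $C$ is low. When $g$ is simple it must be $D_0(g)$, so $C$ is a
core of $g$. In the same way $C'\subset D_0(-g)$.

The set $D_0(-g)$ is connected, does not meet $C$, and contains
$C'\subset U_C$. Hence it lies in $U_C$. The disc $\widehat C$ is thus the
same for $g$ as for $f$, and $X\subset\widehat C\subset G(g)$.

(iii) Let $C$ and $C'$ be cores of $f$ and $-f$. Since $C'\subset U_C$, the
connected set $\widehat C$ does not meet $C'$. It contains
$C\subset D_0(f)$, so it lies in the component of $\Sp^2\setminus C'$
containing $D_0(f)$. That component is the complement of $\widehat{C'}$.
\end{proof}

\subsection{Choosing a point in each cell}

The next lemma is a special case of a selection theorem of Uspenskij
\cite{Us}. We include a direct proof.

\begin{lemma}\label{select}
Let $K$ be a compact set of simple functions. Then there is a continuous
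map $p:K\to\Sp^2$ such that $p(f)\in G(f)$ for all $f\in K$.
\end{lemma}

\begin{proof}
We construct finite families $\mathcal F_0,\dots,\mathcal F_m$ of pairs
$(V,B)$, where $V$ is relatively open in $K$ and $B\subset\Sp^2$ is a closed
topological disc, with the following properties.
\begin{enumerate}
\item[(a)] The sets $V$ of each family cover $K$.
\item[(b)] $B\subset G(g)$ for every $g\in\overline V$.
\item[(c)] If $(V,B)\in\mathcal F_i$ and $(V',B')\in\mathcal F_j$, with
$i<j$ and $V\cap V'\ne\emptyset$, then $B\subset B'$.
\end{enumerate}

Suppose that the families of index less than $j$ have been constructed, and
let $f\in K$. The discs $B$ of the earlier pairs with $f\in\overline V$ all
lie in $G(f)$. By Lemma \ref{fill}(i), some closed disc $B_f\subset G(f)$
contains all of them. (For $j=0$ we take any closed disc in $G(f)$.) By
Lemma \ref{fill}(ii), $f$ has an open neighborhood $V_f$ in $K$ such that
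$(V_f,B_f)$ satisfies (b). We shrink $V_f$ so that it meets none of the
earlier sets $\overline V$ which do not contain $f$. A finite subcover of
$K$ by the sets $V_f$ defines $\mathcal F_j$.

Now triangulate $E\simeq\R^m$. Let $T$ be the finite complex formed by the
$m$-simplices which meet $K$, together with their faces. For a simplex $s$
of $T$, let $K_s$ be the set of points of $K$ which belong to an
$m$-simplex containing $s$. This set is nonempty, and its diameter is at
most twice the mesh.

If the mesh is small, we can choose for each $j$-simplex $s$ a pair
$(V_s,B_s)\in\mathcal F_j$ with $K_s\subset V_s$. When $r$ is a proper face
of $s$ we have $K_s\subset K_r$, so (c) gives $B_r\subset B_s$.

A continuous map from the boundary of a simplex into a closed disc extends
to the simplex. By induction on the skeleta, we thus obtain a continuous
map $p$ on $T$ with $p(s)\subset B_s$ for every $s$. If $f\in K$ lies in
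the $m$-simplex $s$, then $f\in V_s$, and $p(f)\in B_s\subset G(f)$ by (b).
\end{proof}

\begin{corollary}\label{odd}
Let $K=-K$ be a compact set of simple functions. Then there is a continuous
odd map $P:E\to\R^3$ which has no zero in $K$.
\end{corollary}

\begin{proof}
Extend the map $p$ of Lemma \ref{select} to a continuous map $E\to\R^3$,
and put $P(f)=p(f)-p(-f)$. For $f\in K$, the points $p(f)$ and $p(-f)$ are
distinct by Lemma \ref{fill}(iii). If $K$ is empty, take $P=0$.
\end{proof}

\section{Lyusternik--Shnirelman theorem and proof of
Proposition~\ref{planar}}\label{sLS}

We use the same covering theorem as \cite{HHOT2}; see \cite{Ma} for a
proof.

\begin{theorem}[Lyusternik--Shnirelman]
If $m$ closed sets cover $\Sp^{m-1}$, then one of them contains two
antipodal points.
\end{theorem}

It implies that \emph{every continuous odd map
$F:\Sp^{m-1}\to\R^{m-1}$ has a zero}. Indeed, add the coordinate $F_m=0$
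and consider the $m$ closed sets $\{F_i=\max_jF_j\}$. If one of them
contains $x$ and $-x$, then $\max_jF_j(x)=\min_jF_j(x)$, so all the
coordinates $F_j(x)$ vanish.

Let $S\simeq\Sp^{m-1}$ be the unit sphere of $E$. For $j=1,2$ we put
\[
\alpha_j(f)=\mathrm{dist}(f,E\setminus A_j),\qquad
\beta_j(f)=\alpha_j(f)-\alpha_j(-f).
\]
Since $A_j$ is open and does not contain $0$, the function $\alpha_j$ is
finite, continuous, and positive exactly on $A_j$. The function $\beta_j$
is continuous and odd. By Lemma \ref{low}(iii),
\begin{equation}\label{balance}
f\in S\text{ and }\beta_1(f)=0\quad\Longrightarrow\quad
f\in A_1\text{ and }-f\in A_1 .
\end{equation}

\paragraph{The case of $3$-partitions.}
Take $m=5$ and suppose that $\Lk_3(\Om)>\la_5(\Om)$. Choose $\Lambda$
strictly between these two numbers. Then $\Om$ does not contain three
disjoint low sets.

Let $K=\{f\in S:\beta_1(f)=0\}$. For $f\in K$, both $D(f)$ and $D(-f)$ are
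low by \eqref{balance}. Neither can contain two disjoint low sets, since
this would give three in all. So $K$ is a symmetric compact set of simple
functions.

With $P$ given by Corollary \ref{odd}, the continuous odd map
\[
(\beta_1,P):\Sp^4\to\R^4
\]
has no zero. This contradiction proves $\Lk_3(\Om)\le\la_5(\Om)$.

\paragraph{The case of $4$-partitions.}
Take $m=6$ and suppose that $\la_6(\Om)<\Lambda<\Lk_4(\Om)$. Then $\Om$
does not contain four disjoint low sets.

Let $K=\{f\in S:\beta_1(f)=\beta_2(f)=0\}$, and let $f\in K$. Again $f$ and
$-f$ belong to $A_1$. Since $\beta_2(f)=0$, either both belong to $A_2$ or
neither does. The first possibility would give four disjoint low sets.
Hence $f$ is simple.

With $P$ given by Corollary \ref{odd}, the continuous odd map
\[
(\beta_1,\beta_2,P):\Sp^5\to\R^5
\]
has no zero. This contradiction proves $\Lk_4(\Om)\le\la_6(\Om)$ and
completes the proof of Proposition \ref{planar}. \qed

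\section{Eigenvalue ratios}

\subsection{Proof of Theorem \ref{main}}

Suppose first that $\Om$ is connected. Proposition \ref{four} and Theorem
\ref{AB} give $\la_5(\Om)\le\kappa_n\Lambda$ for every
$\Lambda>\la_4(\Om)$. This proves (i) for connected sets.

In general, the spectrum of $\Om$ is the union of the spectra of its
components. Put $\la=\la_4(\Om)$. We may assume that $\la_5(\Om)>\la$. Then
some component $\Om'$ has exactly $j$ eigenvalues not exceeding $\la$, with
$1\le j\le4$. By \cite{AB1,AB2} if $j\le3$, and by the connected case if
$j=4$,
\[
\la<\la_{j+1}(\Om')\le\kappa_n\la .
\]
So $\Om$ has a fifth eigenvalue not exceeding $\kappa_n\la$, which is (i).

For (ii), we combine \eqref{double} with Proposition \ref{planar}:
\[
\la_6\le\kappa_2\,\Lk_3\le\kappa_2\la_5,\qquad
\la_8\le\kappa_2\,\Lk_4\le\kappa_2\la_6 .
\]
The first inequality is the case $m=5$ of the conjecture. The second
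contains the cases $m=6$ and $m=7$, because $\la_6\le\la_7\le\la_8$.
Finally, the union of $m$ disjoint equal balls has
$\la_{m+1}/\la_m=\kappa_n$. \qed

\subsection{The hemisphere and hyperbolic space}

Let $X$ be an open hemisphere of $\Sp^n$ or the hyperbolic space
$\mathbb H^n$. Denote by $\Phi(\la)$ the second Dirichlet eigenvalue of the
geodesic ball of $X$ whose first eigenvalue is $\la$. The function $\Phi$
is continuous and increasing. Every bounded domain $D\subset X$ satisfies
\[
\la_2(D)\le\Phi(\la_1(D)).
\]
This is proved in \cite{AB3} for the hemisphere and in \cite{BL} for
hyperbolic space. It extends to bounded open sets in the same way as
Theorem \ref{AB}.

The proof of Proposition \ref{four} holds without change in $X$, whose
metric is analytic. Proposition \ref{planar} applies when $n=2$, since a
bounded subset of $X$ embeds isometrically in a smooth sphere. Using $\Phi$
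in place of Theorem \ref{AB}, we obtain the following.

\begin{corollary}
Let $\Om\subset X$ be a bounded connected open set. Then
$\la_5(\Om)\le\Phi(\la_4(\Om))$. If $n=2$, then also
$\la_6(\Om)\le\Phi(\la_5(\Om))$ and $\la_8(\Om)\le\Phi(\la_6(\Om))$.
\end{corollary}

\subsection{Discussion of the remaining cases}

The round sphere shows the limits of Proposition \ref{planar}. By
\cite{HHOT2} we have $\Lk_3(\Sp^2)=15/4$, whereas $\la_4(\Sp^2)=2$. So
$\la_5$ cannot be replaced by $\la_4$ in the first inequality. This is why
the case $m=4$ needs the argument of Section \ref{scover} even in dimension
two.

Through \eqref{double}, the next cases $m=8$ and $m=9$ would require
$\Lk_5\le\la_m$. This fails on $\Sp^2$, where $\la_8=\la_9=6$. Indeed, one
cell of any $5$-partition has at most one fifth of the total area. By
Sperner's inequality \cite{Sp}, its first eigenvalue is at least that of
the cap $\{x_3>3/5\}$. This cap is strictly smaller than the nodal domain
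$\{x_3>1/\sqrt3\}$ of $3x_3^2-1$, whose first eigenvalue is $6$. Hence
$\Lk_5(\Sp^2)>6$.

Counting cells by an argument valid for all surfaces of genus zero
therefore cannot give $m=8$ or $m=9$, and another ingredient is needed
there.

\end{document}
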